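\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\let\ve=\varepsilon
\let\vp=\varphi
\def\ma{\mathfrak a}
\def\mm{\mathfrak m}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\X{\mathcal X}
\def\z{\mathbf z}
\def\SL{\mathrm{SL}_2}
\def\abgd{\alpha,\beta,\gamma,\delta}
\def\msum{\mathop{\sum\nolimits^*}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The fourth moment to prime power moduli]{The fourth moment of Dirichlet $L$-functions\\ to prime power moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

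\begin{abstract}
We prove the asymptotic formula for the fourth moment of Dirichlet $L$-functions at the central point with the unconditional error term $O(q^{-1/9+\ve})$, when $q$ is a high power of a prime or, more generally, has a small radical. For these moduli the previous exponent was $1/20$, or $1/14$ under the Ramanujan--Petersson conjecture. The proof replaces the usual bounds for bilinear forms in Kloosterman sums by a weighted sixth moment inequality along $p$-adic unipotent orbits, which we derive from decoupling, and by the solution of a spacing problem for pairs of lattices.
\end{abstract}
\maketitle

\section{Introduction}
The fourth moment is the highest even moment of Dirichlet $L$-functions to a single modulus for which an asymptotic formula is known, and the size of its error term is a natural test of our understanding of this family. Let $q\not\equiv2\pmod4$, let $\vp^*(q)$ be the number of primitive characters modulo $q$, and write
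\begin{equation}\label{eqmain}
\frac1{\vp^*(q)}\msum_{\chi(\bmod q)}|L(\tfrac12,\chi)|^4=\prod_{p\mid q}\frac{(1-p^{-1})^3}{1+p^{-1}}P_4(\log q)+E(q).
\end{equation}
Here $P_4$ is the quartic polynomial predicted by Conrey, Farmer, Keating, Rubinstein, and Snaith \cite{CFK+05}. It is specified in Section \ref{secshift}, and its coefficients depend only on the primes dividing $q$. Their conjecture asserts that $E(q)\ll q^{-1/2+\ve}$.

The leading term in \eqref{eqmain} was obtained by Heath-Brown \cite{HB81} for almost all $q$ and by Soundararajan \cite{Sou07} for all $q$. The first power saving is due to Young \cite{You11}, for prime moduli. His exponent $5/512$ was raised to $1/20$ by Blomer, Fouvry, Kowalski, Michel, and Mili\'cevi\'c \cite{BFK+17a,BFK+17b}. For general moduli, Wu \cite{Wu23} proved
\begin{equation}\label{eqWu}
E(q)\ll q^{-\frac1{14}+\frac37\theta+\ve},
\end{equation}
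where $\theta$ is an admissible exponent towards the Ramanujan--Petersson conjecture. The value $\theta=7/64$ of Kim and Sarnak \cite{Kim03} gives the exponent $11/448$. Gao and Zhao \cite{GZ25} then evaluated the twisted moment for prime powers. Gao, Wu, and Zhao \cite{GWZ25} improved on both works, proving $E(q)\ll q^{-1/20+\ve}$ for all $q$. To our knowledge this is the best unconditional bound in the literature, even for powers of a fixed prime.

The exponent $1/14$ in \eqref{eqWu} comes from a diagonal term in the bounds of Kerr, Shparlinski, Wu, and Xi \cite{KSWX23}, so no progress on $\theta$ would improve it. In this paper we go beyond it in the depth aspect. Let $q^*$ denote the product of the primes dividing $q$.

\begin{theorem}\label{thmmain}
For every $\ve>0$ there is a constant $A=A(\ve)$ such that, for all $q\not\equiv2\pmod 4$,
\[
E(q)\ll_\ve (q^*)^{A}\,q^{-\frac19+\ve}.
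\]
In particular, $E(q)\ll_\ve q^{-1/9+\ve}$ for $q=p^n$ with $n\ge n_0(\ve)$, uniformly in the prime $p$.
\end{theorem}

\begin{remark}
The theorem is unconditional. It gives the exponent $1/9$ whenever $q^*=q^{o(1)}$, for example for $q=2^n$ and $q=n!$. It gives nothing new when $q^*$ is large, in particular for prime moduli, and it falls short of the conjectured exponent $1/2$.
\end{remark}

The problem is to bound sums of $d(m)d(n)$ over $m\equiv\pm n\pmod q$, with $m\asymp M$, $n\asymp N$, and $N$ much larger than $M$. Such a sum can be written as
\[
\frac1q\msum_{x(\bmod q)}F_1\Big(\frac xq+\frac iM\Big)F_2\Big(\frac xq+\frac iN\Big)
\]
with automorphic functions $F_1,F_2$, which is the point of view of Blomer and Michel \cite{BMi23}. We factor $q=Qr$ with $Q$ close to $q^{1/3}$ and split $x$ into classes modulo $r$. The sums over the classes are then values of one function $\Phi$ at about $r$ points of a homogeneous space. We prove that $\Phi$ has square-root cancellation in the sixth moment, and that the points are essentially distinct at the scale on which $\Phi$ varies. H\"older's inequality then saves $r^{-1/6}\approx q^{-1/9}$.

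This division into a mean value and a spacing problem is modelled on the method of Bombieri and Iwaniec \cite{BI86}, into which Bourgain \cite{Bou17} introduced decoupling. Our mean value rests on the Bourgain--Demeter theorem \cite{BD15} for the parabola, iterated in small steps as in Pramanik and Seeger \cite{PS07}. Since $F_1,F_2$ grow in the cusp, we need a weighted form, in the spirit of the refined decoupling of Guth, Iosevich, Ou, and Wang \cite{GIOW20}. Related tools underlie the effective equidistribution theorems of Lindenstrauss, Mohammadi, and Wang \cite{LMW22}. Factorizations of $q$ have been exploited before in the cuspidal analogue of \eqref{eqmain}, through Weyl differencing \cite{BM15,MQW25} and through the representation theory of $\SL(\Z/q\Z)$ \cite{Pas25,BP26}.

\subsection{The shifted fourth moment}\label{secshift}
For $\ma\in\{0,1\}$ put
\[
\mathcal M_\ma=\frac2{\vp^*(q)}\msum_{\substack{\chi(\bmod q)\\ \chi(-1)=(-1)^\ma}}L(\tfrac12+\alpha,\chi)L(\tfrac12+\beta,\chi)L(\tfrac12+\gamma,\overline\chi)L(\tfrac12+\delta,\overline\chi).
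\]
Let $\zeta_q$ be the zeta function without its Euler factors at $p\mid q$, and set
\begin{gather*}
Z_q(\abgd)=\frac{\zeta_q(1+\alpha+\gamma)\zeta_q(1+\alpha+\delta)\zeta_q(1+\beta+\gamma)\zeta_q(1+\beta+\delta)}{\zeta_q(2+\alpha+\beta+\gamma+\delta)},\\
X_\alpha=\Big(\frac q\pi\Big)^{-\alpha}\frac{\Gamma(\frac14+\frac{\ma-\alpha}2)}{\Gamma(\frac14+\frac{\ma+\alpha}2)}.
\end{gather*}
The predicted main term is
\begin{align*}
\mathfrak M_\ma={}&Z_q(\abgd)+X_\alpha X_\beta X_\gamma X_\delta Z_q(-\gamma,-\delta,-\alpha,-\beta)\\
&+X_\alpha X_\gamma Z_q(\beta,-\gamma,\delta,-\alpha)+X_\beta X_\gamma Z_q(\alpha,-\gamma,\delta,-\beta)\\
&+X_\alpha X_\delta Z_q(\beta,-\delta,\gamma,-\alpha)+X_\beta X_\delta Z_q(\alpha,-\delta,\gamma,-\beta).
\end{align*}
It is holomorphic for small shifts \cite[Section 2.5]{CFK+05}. The main term of \eqref{eqmain} is the value of $\frac12(\mathfrak M_0+\mathfrak M_1)$ at the origin, so Theorem \ref{thmmain} is contained in the following result.

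\begin{theorem}\label{thmshift}
For $\ma\in\{0,1\}$ and shifts $\ll(\log q)^{-1}$, we have
\[
\mathcal M_\ma=\mathfrak M_\ma+O_\ve\big((q^*)^{A(\ve)}q^{-\frac19+\ve}\big).
\]
\end{theorem}

By the maximum modulus principle, as in \cite[Section 1.1]{Wu23}, we may assume that the shifts, and the sums and differences of any two of them, are $\asymp(\log q)^{-1}$.

\subsection{Notation}
We write $e(x)=e^{2\pi ix}$, $c_q(n)$ for the Ramanujan sum, and $\sigma_{\alpha,\beta}(n)=\sum_{ab=n}a^{-\alpha}b^{-\beta}$. A starred sum runs over primitive characters or reduced residues. From now on $\theta=7/64$. The letter $P$ denotes a square-free integer $>1$ with $q\mid P^\infty$. The notation
\[
U\preceq V
\]
means that for every $\ve>0$ there is $C=C(\ve)$ with $|U|\le P^Cq^\ve V$. We use the divisor bound and the estimate $\sum_{0<|n|\le x}(n,r)\ll xr^\ve$ without comment. The shifts do not occur after Section \ref{secoutline}, and their letters are then reused.

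\section{Background and auxiliary lemmas}
\subsection{The main terms and the terms with $M$ and $N$ close}
Let
\[
\kappa_q(k)=\sum_{d\mid(q,k)}\vp(d)\mu(q/d),
\]
so that $\sum^*_{\chi(\bmod q)}\chi(m)\overline\chi(n)=\kappa_q(m-n)$ for $(mn,q)=1$. The approximate functional equation and a dyadic partition of unity lead to the sums
\[
B^\pm_{M,N}=\frac1{\vp^*(q)}\sum_{(mn,q)=1}\kappa_q(m\pm n)\frac{\sigma_{\alpha,\beta}(m)\sigma_{\gamma,\delta}(n)}{\sqrt{mn}}V\Big(\frac{mn}{q^2}\Big)W\Big(\frac mM\Big)W\Big(\frac nN\Big),
\]
with the extra condition $m<n$ in $B^-_{M,N}$. Here the shifts may have been permuted and negated, $W$ is a fixed smooth function supported in $[1,2]$, and
\[
V(x)=\frac1{2\pi i}\int_{(1)}\mathcal G(s)x^{-s}\frac{ds}s,
\]
where $\mathcal G$ is holomorphic and $\ll_j q^\ve(1+|s|)^{-j}$ in $0\le\operatorname{Re}s\le1$ for every $j$. We quote the following from \cite[Sections 3, 4, 7, 8 and Theorem 3.1]{Wu23}. For odd characters see also \cite[Section 8.3]{You11}.

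\begin{lemma}[Wu]\label{lemWu}
Up to $O(q^{-1/3+\ve})$, the difference $\mathcal M_\ma-\mathfrak M_\ma$ is a linear combination, with bounded coefficients, of $O(q^\ve)$ terms $B^\pm_{M,N}-\mathcal P^\pm_{M,N}$ with $M\ll N$ and $MN\le q^{2+\ve}$. These satisfy
\[
\mathcal P^\pm_{M,N}\ll q^\ve(M/N)^{\frac12},\qquad B^\pm_{M,N}-\mathcal P^\pm_{M,N}\ll q^{-\frac12+\theta+\ve}(N/M)^{\frac12}.
\]
\end{lemma}

\subsection{Decoupling modulo prime powers}
Let $p$ be a prime, $k\ge0$, and let $(c_y)_{y\in\Z}$ be finitely supported. For $I\subset\Z$ put
\[
f_I(s,t)=\sum_{y\in I}c_y\,e\Big(\frac{sy+ty^2}{p^{2k}}\Big).
\]
Let $\E$ denote the mean over $s,t$ modulo $p^{2k}$. Put $[I]=\sum_\tau(\E|f_\tau|^6)^{1/3}$, where $\tau$ runs over the classes modulo $p^k$ contained in $I$. Let $D_p(k)$ be the least constant such that
\[
\E|f_\Z|^6\le D_p(k)[\Z]^3
\]
for all $(c_y)$. Trivially $D_p(k)\le p^{3k}$. The next lemma is the $p$-adic form of decoupling for the parabola. Since we need uniformity in $p$, we include the proof, which follows Li \cite{Li21,Li22}.

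\begin{lemma}\label{lemdec}
For every $\ve>0$ there is $k\ge1$ such that $D_p(k)\le p^{\ve k}$ for all primes $p$.
\end{lemma}
\begin{proof}
Write $D=D_p$. If $I=y_0+p^a\Z$ with $a\le k$, then
\begin{equation}\label{eqrescale}
\E|f_I|^6\le D(k-a)[I]^3.
\end{equation}
To see this, substitute $y=y_0+p^ay'$ and $s+2ty_0=s_0+p^as'$. For fixed $s_0$, the definition of $D(k-a)$ applies in the variables $s',t$. Then use Minkowski's inequality in $s_0$.

For $1\le a,b\le k$, let $B(a,b)$ be the least constant such that
\[
\E|f_I|^2|f_J|^4\le B(a,b)[I][J]^2
\]
for all $(c_y)$ and all classes $I$ modulo $p^a$ and $J$ modulo $p^b$ that are distinct modulo $p$. H\"older's inequality gives
\begin{equation}\label{eqBtriv}
B(a,b)\le D(k-a)^{\frac13}D(k-b)^{\frac23},\qquad B(1,1)\le p^{4b}B(b,b).
\end{equation}
For distinct classes $I,J$ modulo $p$, Cauchy's inequality gives $\E|f_If_J|^3\le B(1,1)[\Z]^3$. Expanding $(\sum_{I(\bmod p)}|f_I|)^6$ and using \eqref{eqrescale}, we obtain
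\begin{equation}\label{eqbil}
D(k)\le D(k-1)+p^6B(1,1)^{\frac13}D(k-1)^{\frac23}.
\end{equation}

Next, for $a\le2b\le k$ we claim that
\begin{equation}\label{eqiter}
B(a,b)\le4B(2b,b)\le4B(b,2b)^{\frac12}D(k-b)^{\frac12}.
\end{equation}
After translating $y$, we may suppose that $J=p^b\Z$, so that the elements of $I$ are prime to $p$. Split $I$ into classes $I'$ modulo $p^{2b}$. The average over $t$ shows that $\E f_{I'}\overline{f_{I''}}|f_J|^4$ vanishes unless $I'$ and $I''$ have the same square modulo $p^{2b}$. This leaves at most four $I''$ for each $I'$, and proves the first inequality. The second follows from \eqref{eqrescale} and
\[
(\E|f_I|^2|f_J|^4)^2\le\E|f_J|^2|f_I|^4\cdot\E|f_J|^6.
\]

Call $\lambda\ge0$ admissible if there is $C$ with $D_p(k)\le p^{\lambda k+C}$ for all $p,k$. Suppose that the infimum $\lambda_0$ of these numbers is positive. Fix an integer $n\ge14/\lambda_0$ and an admissible $\lambda<\lambda_0+2^{-n}$. For $k\ge2^n$ put $b=\lfloor k/2^n\rfloor$. Applying \eqref{eqiter} $n$ times and then \eqref{eqBtriv}, we find
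\[
B(1,1)\le16p^{4b+\lambda k+C-\lambda nb/2}\le16p^{\lambda k+C-3b}.
\]
Now \eqref{eqbil} gives $D(k)-D(k-1)\le p^{(\lambda-2^{-n})k+C+9}$. Summing over $k$ shows that the positive number $\lambda-2^{-n}$ is admissible, a contradiction. Hence $\lambda_0=0$, and the lemma follows.
\end{proof}

\subsection{Automorphic preliminaries}
Let $\Q_P=\prod_{p\mid P}\Q_p$ and $\Z_P=\prod_{p\mid P}\Z_p$, and put
\[
G=\SL(\R)\times\SL(\Q_P),\qquad\Gamma=\SL(\Z[1/P]),\qquad\X=\Gamma\backslash G.
\]
Let $K=\SL(\Z_P)$, and let $K(L)$ be its principal congruence subgroup of level $L\mid P^\infty$. We normalize Haar measures so that $K$ and $\X$ have mass $1$. Write
\[
a(y)=\mat{y^{1/2}}00{y^{-1/2}}\in\SL(\R),\qquad u(t)=\mat1t01\in\SL(\Q_P).
\]
These lie in different factors of $G$, and hence commute.

A point $z=\Gamma(g_\infty,g_P)$ determines the unimodular lattice of row vectors
\[
\Lambda(z)=\{v\in\Z[1/P]^2:vg_P\in\Z_P^2\}\,g_\infty,
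\]
and this identifies $\X/K$ with $\SL(\Z)\backslash\SL(\R)$. For $t\in\Z[1/P]$ we have
\begin{equation}\label{eqlattice}
\Lambda\big(a(1/M)u(t)\big)=\big\{\big(m/\sqrt M,\ (h-mt)\sqrt M\big):m,h\in\Z\big\}.
\end{equation}

Let $H(z)$ be the reciprocal of the length of a shortest nonzero vector of $\Lambda(z)$. Then $H>1/2$, the set $\{H\ge U\}$ has measure $O(U^{-2})$, and $\Lambda(z)$ has $O(RH(z)+R^2)$ nonzero vectors of length at most $R$. Where $H>1$, the function $H$ is smooth and $DH\ll_DH$ for each left invariant differential operator $D$ on $\SL(\R)$. We have $H(zg)\asymp H(z)$ for bounded $g\in\SL(\R)$. Also
\begin{equation}\label{eqHshift}
H(zu(t))\le LH(z)\qquad(t\in L^{-1}\Z_P),
\end{equation}
since $L\Lambda(zu(t))\subset\Lambda(z)$. We shall use the weight
\begin{equation}\label{eqw}
w=\min(H,Y)^2,\qquad Y=q^{\frac19},
\end{equation}
for which $\int_\X w\preceq1$ and $\int_\X w^2\ll Y^2$.

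The bound of Kim and Sarnak \cite{Kim03}, at the finite and infinite places, gives the following standard decay of matrix coefficients; see \cite[Section 9.1]{Ven10}.

\begin{lemma}\label{lemmix}
Let $f_1,f_2\in L^2(\X)$ be $K(P^2)$-invariant and of mean zero. If $t\in\Z[1/P]$ has denominator $L$, then
\[
\int_\X f_1(z)f_2(zu(t))\,dz\ll_\ve P^{C(\ve)}L^{-1+2\theta+\ve}\|f_1\|_2\|f_2\|_2.
\]
If $g\in\SL(\R)$ and $\Omega$ is the derivative along $\mathrm{SO}(2)$, then
\[
\int_\X f_1(z)f_2(zg)\,dz\ll_\ve\|g\|^{-1+2\theta+\ve}\prod_{i=1,2}\big(\|f_i\|_2+\|\Omega f_i\|_2\big).
\]
\end{lemma}

\section{Outline of the proof}\label{secoutline}
In this section we deduce Theorem \ref{thmshift} from the following estimate, whose proof occupies the rest of the paper.

\begin{theorem}\label{thmC}
Suppose that $q\mid P^\infty$ and $P\le q^{1/50}$. Let $W_1,\dots,W_4$ be smooth functions supported in $[1,2]$, with $C^{20}$-norms at most $1$. Put $M=M_1M_2$, $N=N_1N_2$, $T=(N/M)^{1/2}$, and
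\[
\mathcal C=\frac1{q\sqrt{MN}}\sum_{(m_1m_2n_1n_2,P)=1}c_q(m_1m_2\pm n_1n_2)\prod_{i=1,2}W_i\Big(\frac{m_i}{M_i}\Big)W_{i+2}\Big(\frac{n_i}{N_i}\Big).
\]
If
\begin{equation}\label{eqrange}
q^{\frac14}\le T\le q^{\frac58},\qquad q^{\frac78}\le\sqrt{MN}\le q^{\frac98},
\end{equation}
then $\mathcal C\preceq q^{-1/9}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thmshift}]
Take $P=q^*$. If $P>q^{1/100}$, the assertion follows from the convexity bound, so suppose that $P\le q^{1/100}$. In Lemma \ref{lemWu}, the terms with $N<8q^{1/2}M$ are $O(q^{-9/64+\ve})$. For the others we have $\mathcal P^\pm_{M,N}\ll q^{-1/4+\ve}$. It remains to prove that $B^\pm_{M,N}\preceq q^{-1/9}$ for $N\ge8q^{1/2}M$.

Open the divisor functions and apply dyadic partitions to $m_1,m_2,n_1,n_2$. Separate the variables in $V$ and $W$ by Mellin inversion, using the line $\operatorname{Re}s=1/\log q$ for $V$. The Mellin transforms decay rapidly, while the $C^{20}$-norms of the resulting weights grow polynomially. As $\vp^*(q)\gg q^{1-\ve}$, it suffices to prove $\mathcal C'\preceq q^{-1/9}$, where $\mathcal C'$ is the sum $\mathcal C$ with $\kappa_q$ in place of $c_q$. Here $M,N$ have changed by bounded factors, and we have $T\ge q^{1/4}$ and $MN\ll q^{2+\ve}$.

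Since $|\kappa_q(k)|\le(q,k)$ and $m_1m_2\ne n_1n_2$, we have $\mathcal C'\preceq\sqrt{MN}/q$. For a second bound, apply Poisson summation to $n_1,n_2$ modulo $q$. With $m=m_1m_2$ and dual variables $h_1,h_2$, the complete sum is
\[
\msum_{\chi(\bmod q)}\chi(\mp mh_1h_2)\tau(\overline\chi)^2,
\]
where $\tau$ is the Gauss sum. It vanishes unless $(h_1h_2,q)=1$. In that case it equals $\sum^*_{t(\bmod q)}\kappa_q(t\pm mh_1h_2)S(1,t;q)$, which is $O(q^{3/2+\ve})$ by Weil's bound for the Kloosterman sum. Hence $\mathcal C'\preceq q^{1/2}/T$. By these two bounds we may assume that
\[
\sqrt{MN}\ge q^{\frac89},\qquad T\le q^{\frac{11}{18}}.
\]

Finally, $\kappa_q$ is multiplicative in $q$, with
\[
\kappa_p=(1-p^{-1})c_p-p^{-1},\qquad\kappa_{p^j}=(1-p^{-1})c_{p^j}\quad(j\ge2).
\]
So $\kappa_q$ is a combination of the sums $c_{q/d}$, $d\mid P$, with coefficients of size at most $1$. As $q/d\ge q^{0.99}$, Theorem \ref{thmC} applies to each modulus $q/d$.
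\end{proof}

The mean value needed for Theorem \ref{thmC} is proved in Section \ref{secsixth}. We transfer $\mathcal C$ to $\X$ in Section \ref{secinitial}, solve the spacing problem in Section \ref{secspacing}, and combine the results in Section \ref{secfar}.

\section{A sixth moment along unipotent orbits}\label{secsixth}
\begin{definition}
A bounded measurable function $F$ on $\X$ is \emph{primitive} if it is right invariant under $K(P^2)$ and $u(\Z_P)$, and
\[
\sum_{j(\bmod p)}F(zu(j/p))=0\qquad\text{for all }z\in\X\text{ and }p\mid P.
\]
\end{definition}
A primitive function has mean zero.

\begin{proposition}\label{prosixth}
Let $F$ be primitive with $|F|^2\le w$, and let $Q\mid q$. For $y$ modulo $Q$, let $c_y\in\mathbb C$ and $b_y>0$ satisfy $|c_y|^2\le b_y$. Then
\[
\int_\X\frac{\big|\sum_yc_yF(zu(y/Q))\big|^6}{\big(\sum_yb_yw(zu(y/Q))\big)^2}\,dz\preceq\sum_yb_y.
\]
\end{proposition}
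\begin{proof}
Given $\ve$, take $k$ from Lemma \ref{lemdec} and put $L=P^{2k}$. Define
\[
F_\eta(z)=\frac1L\sum_{j(\bmod L)}F(zu(j/L))e(-\eta j/L),\qquad w^*(z)=\max_{j(\bmod L)}w(zu(j/L)).
\]
Then $F=\sum_{\eta(\bmod L)}F_\eta$, and by primitivity $F_\eta=0$ unless $(\eta,P)=1$. We have $|F_\eta|^2\le w^*$, and $w\le w^*\le L^2w$ by \eqref{eqHshift}. Both $F_\eta$ and $w^*$ are invariant under $K(L^3)$ and $u(\Z_P)$, and
\begin{equation}\label{eqeigen}
F_\eta(zu(h))=e(\eta h)F_\eta(z),\qquad w^*(zu(h))=w^*(z)\qquad(h\in L^{-1}\Z).
\end{equation}

Fix $\eta$ prime to $P$, and write
\[
Z(z)=\sum_yc_yF_\eta(zu(y/Q)),\qquad\Sigma(z)=\sum_yb_yw^*(zu(y/Q)).
\]
Let $\Delta(Q)$ be the least constant such that
\[
\int_\X|Z|^6\Sigma^{-2}\le\Delta(Q)\sum_yb_y\int_\X w^*
\]
for all permitted $c_y,b_y$. Powers of $L$ are acceptable losses, so it suffices to prove $\Delta(Q)\le P^{36k}Q^\ve$. Cauchy's inequality gives $|Z|^2\le Q\Sigma$, whence $\Delta(Q)\le Q^3$. It is therefore enough to show that
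\begin{equation}\label{eqstep}
\Delta(Q)\le p^{\ve k}\Delta(Q/p^k)\qquad\text{if }p^m\parallel Q,\ m\ge12k.
\end{equation}

For integers $1\le s,t\le p^{2k}$, consider the element
\[
g=g_{s,t}=\begin{pmatrix}A&0\\C&A^{-1}\end{pmatrix}\in\SL(\Q_p),\qquad A=1+\frac{sQ}{2p^{2k}},\quad C=-\frac{tQ^2}{p^{2k}},
\]
taken to be the identity at the other places. Put $v=y/Q$ and $h=(sy+ty^2)/p^{2k}$. At the place $p$ we have
\[
u(-v)gu(v)=\begin{pmatrix}A-Cv&(A-A^{-1})v-Cv^2\\C&A^{-1}+Cv\end{pmatrix}.
\]
The numbers $A-1$, $C$, $Cv$ are divisible by $p^{m-2k-1}$. The upper right entry equals $h-(A-1)^2v/A$, which lies in $h+p^{m-4k-2}\Z_p$. So the matrix is $u(h)$ times a matrix congruent to the identity modulo $p^{m-4k-2}$. Since $m-4k-2\ge6k$, and $h$ is integral at the other primes, we obtain
\[
gu(v)\in u(v)u(h)\,u(\Z_P)K(L^3).
\]
By \eqref{eqeigen},
\[
Z(zg_{s,t})=\sum_yc_yF_\eta(zu(y/Q))\,e\Big(\frac{\eta(sy+ty^2)}{p^{2k}}\Big),
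\]
while each term of $\Sigma(z)$ is unchanged when $z$ is replaced by $zg_{s,t}$.

Let $Z_\tau,\Sigma_\tau$ be the parts of $Z,\Sigma$ with $y\equiv\tau\pmod{p^k}$. Lemma \ref{lemdec} and H\"older's inequality give
\[
\E|Z(zg)|^6\le p^{\ve k}\Big(\sum_\tau\big(\E|Z_\tau(zg)|^6\big)^{\frac13}\Big)^3\le p^{\ve k}\,\Sigma(z)^2\sum_\tau\frac{\E|Z_\tau(zg)|^6}{\Sigma_\tau(z)^2}.
\]
Divide by $\Sigma(z)^2$ and integrate over $z$. The invariance of the measure yields
\[
\int_\X|Z|^6\Sigma^{-2}\le p^{\ve k}\sum_\tau\int_\X|Z_\tau|^6\Sigma_\tau^{-2}.
\]
After the substitution $z\mapsto zu(-\tau/Q)$, each integral on the right has the original form, with $Q/p^k$ in place of $Q$. This proves \eqref{eqstep}.
\end{proof}

\section{Initial treatment of the off-diagonal terms}\label{secinitial}
From now on we work under the hypotheses of Theorem \ref{thmC}. In particular $q\ge2^{50}$. Put $T_1=q/M$ and $T_2=N/q$. By \eqref{eqrange},
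\begin{equation}\label{eqTi}
T_1T_2=T^2,\qquad q^{\frac18}\le Tq^{-\frac18}\le T_i\le q^{\frac34}.
\end{equation}
For an integer $x$ define elements of $G$ and $G^2$ by
\[
z_1(x)=a(1/M)u(x/q),\qquad z_2(x)=a(1/N)u(x/q),\qquad\z(x)=(z_1(x),z_2(x)).
\]

\subsection{Passage to lattices}
By symmetry, suppose that $\rho=(M_2/M_1)^{1/2}\ge1$, and set
\[
F_1^0(z)=\rho\sum_{(v_1,v_2)\in\Lambda(z)}W_1(\rho v_1)\widehat W_2(\rho v_2),
\]
where $\widehat W_2$ is the Fourier transform. Poisson summation in $m_2$ and \eqref{eqlattice} show that, for $t\in\Z[1/P]$,
\[
F_1^0\big(a(1/M)u(t)\big)=\frac1{\sqrt M}\sum_{m_1,m_2}W_1\Big(\frac{m_1}{M_1}\Big)W_2\Big(\frac{m_2}{M_2}\Big)e(m_1m_2t).
\]
Define $F_2^0$ in the same way for the sum of $e(\pm n_1n_2t)$, reflecting the Fourier transform in the case of the minus sign. For each fixed operator $D$ of order at most $8$, the bound for the number of lattice vectors gives
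\[
DF_1^0(z)\ll\rho\sum_{0\ne v\in\Lambda(z)}(1+\rho|v|)^{-3}\ll H(z)
\]
uniformly in $\rho\ge1$, and likewise $DF_2^0\ll H$.

The operator
\[
\Pi F(z)=\sum_{d\mid P}\frac{\mu(d)}d\sum_{j(\bmod d)}F(zu(j/d))
\]
takes bounded $K$-invariant functions to primitive functions. In the exponential sums above it imposes coprimality to $P$. Opening the Ramanujan sum, we get
\begin{equation}\label{eqCF}
\mathcal C=\frac1q\msum_{x(\bmod q)}\Pi F_1^0(z_1(x))\,\Pi F_2^0(z_2(x)).
\end{equation}

\subsection{The contribution of the cusp}
\begin{lemma}\label{lemheight}
Let $U_1,U_2\ge1/2$ and $U=U_1U_2$. The number of reduced classes $x$ modulo $q$ with $H(z_i(x))\ge U_i$ for $i=1,2$ is
\[
\preceq\frac q{U^2}+\frac q{TU}.
\]
\end{lemma}
\begin{proof}
By \eqref{eqlattice} there are integer pairs $(m_i,k_i)\ne(0,0)$ with $k_i\equiv-m_ix\pmod q$ and
\[
|m_1|\le\frac{\sqrt M}{U_1},\quad|k_1|\le\frac q{U_1\sqrt M},\quad|m_2|\le\frac{\sqrt N}{U_2},\quad|k_2|\le\frac q{U_2\sqrt N}.
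\]
All four bounds are less than $q$, and $(m_i,q)=(k_i,q)=g_i$, say. So all four integers are nonzero. Fix $g_1,g_2$. The integers $A=m_1k_2/(g_1g_2)$ and $B=m_2k_1/(g_1g_2)$ satisfy
\[
A\equiv B\ \Big(\bmod\frac q{[g_1,g_2]}\Big),\qquad0<|A|\le\frac q{TUg_1g_2},\qquad0<|B|\le\frac{qT}{Ug_1g_2}.
\]
There are $\ll q(TUg_1g_2)^{-1}(T/U+1)$ such pairs. Each comes from $O(q^\ve)$ quadruples $(m_1,k_1,m_2,k_2)$, and each quadruple allows at most $g_1$ classes $x$.
\end{proof}

Fix a smooth function $\omega$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. With $Y$ as in \eqref{eqw}, put
\[
F_i=\Pi\big(\omega(H/Y)F_i^0\big).
\]
For $D$ of order at most $8$, the functions $DF_i$ are primitive, and \eqref{eqHshift} gives
\begin{equation}\label{eqFw}
|DF_i|^2\preceq w.
\end{equation}
Moreover, $F_i=\Pi F_i^0$ where $H\le Y/P$, and both functions are $\preceq H$ everywhere. We apply Lemma \ref{lemheight} dyadically, noting that $H(z_i(x))\le q$. It shows that replacing $\Pi F_i^0$ by $F_i$ in \eqref{eqCF} costs $\preceq Y^{-1}+T^{-1}\ll q^{-1/9}$. It also gives
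\begin{equation}\label{eqww}
\msum_{x(\bmod q)}w(z_1(x))w(z_2(x))\preceq q(1+Y^2/T)\ll q.
\end{equation}

\subsection{Splitting the modulus}
Let $Q$ be the largest integer with $Q^3\mid q$, and put $r=q/Q$. Then $r$ and $q$ have the same prime factors, and
\begin{equation}\label{eqQr}
Q^2\mid r,\qquad q^{\frac23}\le r\le P^2Q^2.
\end{equation}
Let $\mathcal R=\{1\le x\le r:(x,r)=1\}$. Define two functions on $\X^2$ by
\begin{align*}
\Phi(z_1,z_2)&=\sum_{y(\bmod Q)}F_1(z_1u(y/Q))F_2(z_2u(y/Q)),\\
S(z_1,z_2)&=\sum_{y(\bmod Q)}w(z_1u(y/Q))w(z_2u(y/Q)).
\end{align*}
Since $z_i(x+ry)=z_i(x)u(y/Q)$, Theorem \ref{thmC} will follow from
\begin{equation}\label{eqgoal}
\sum_{x\in\mathcal R}|\Phi(\z(x))|\preceq q^{\frac89}.
\end{equation}
In the same notation, \eqref{eqww} reads
\begin{equation}\label{eqS}
\sum_{x\in\mathcal R}S(\z(x))\preceq q.
\end{equation}

We next record the symmetries of $\Phi$ and $S$. For $k=\mat ABCD\in K(P^2)$ write $\tilde k=\mat A{B/Q}{CQ}D$. Then
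\[
\tilde k\,u(y/Q)=u(y'/Q)\begin{pmatrix}(Cy+D)^{-1}&0\\CQ&Cy+D\end{pmatrix},\qquad y'=\frac{Ay+B}{Cy+D}.
\]
The last matrix lies in $K(P^2)$. The map $y\mapsto y'$ permutes the classes modulo $Q$, and this permutation depends only on $k$ modulo $Q$. Hence $\Phi$ and $S$ are right invariant under the group
\[
\mathbf K=\{(\tilde k_1,\tilde k_2):k_1,k_2\in K(P^2),\ k_1\equiv k_2\ (\mathrm{mod}\ Q)\},
\]
whose measure is at least $P^{-12}Q^{-3}$.

Fix a symmetric open neighbourhood $\mathcal B$ of the identity in $\SL(\R)$, so small that all entries of $g-I$ have size at most $1/2$ for $g$ in the product set $\mathcal B\mathcal B$. The Sobolev inequality gives
\begin{equation}\label{eqSob}
|\Phi(\z)|\ll\sum_D\int_{\mathcal B\times\mathcal B}|D\Phi(\z\mathbf g)|\,d\mathbf g,
\end{equation}
where $D$ runs over the monomials of order at most $7$ in fixed bases of the Lie algebras of the two copies of $\SL(\R)$. Each $D\Phi$ has the same form as $\Phi$, with $F_i$ replaced by a derivative $D_iF_i$.

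\section{The spacing problem}\label{secspacing}
For $x\in\mathcal R$ put $A_x=\mat rx01$ and
\[
\Lambda_x=A_x\Z^2=\{(s,t)^{\top}\in\Z^2:s\equiv xt\ (\mathrm{mod}\ r)\}.
\]
These lattices are distinct. Suppose that a rational matrix $\xi$ maps $\Lambda_x$ into $\Lambda_{x'}$. The columns of $r\xi$ lie in $\Lambda_{x'}$, and $r\xi(x,1)^\top\in r\Z^2$. So $r\xi=\mat abcd$ is integral, and
\begin{equation}\label{eqrank}
a\equiv x'c,\qquad d\equiv-xc,\qquad b\equiv-xx'c\pmod r.
\end{equation}
In particular, the four entries have the same greatest common divisor with $r$.

\begin{definition}
A \emph{coincidence} is a quadruple $(x,x',\phi_1,\phi_2)$, with $x,x'\in\mathcal R$ and $\phi_1,\phi_2\in\SL(\Q)$, such that
\begin{enumerate}
\item the matrices $A_{x'}^{-1}\phi_1A_x$ and $A_{x'}^{-1}\phi_2A_x$ are integral and congruent modulo $Q$;
\item the diagonal entries of $\phi_1,\phi_2$ lie in $[\frac12,\frac32]$, and
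\[
|(\phi_1)_{12}|\le\frac{T_1}2,\quad|(\phi_1)_{21}|\le\frac1{2T_1},\quad|(\phi_2)_{12}|\le\frac1{2T_2},\quad|(\phi_2)_{21}|\le\frac{T_2}2.
\]
\end{enumerate}
\end{definition}

We count coincidences with weights. Let $\mm(x)$ be the number of $\psi\in\SL(\Q)$ with $|\psi_{12}|\le2/T_2$ and $|\psi_{21}|\le2/T_1$ such that $\psi\Lambda_x=\Lambda_{x'}$ for some $x'\in\mathcal R$. Clearly $\mm(x)\ge1$.

\begin{lemma}\label{lemtube}
We have $\sum_{x\in\mathcal R}\mm(x)\preceq r+r^2/T^2$.
\end{lemma}
\begin{proof}
Write $r\psi=\mat abcd$, so that $|b|\le2r/T_2<r$ and $|c|\le2r/T_1<r$. If $bc=0$, then \eqref{eqrank} forces $\psi=\pm I$. Otherwise the equation $ad=r^2+bc\ne0$ has $O(q^\ve)$ solutions for given $b,c$. By \eqref{eqrank}, each matrix allows at most $(c,r)$ values of $x$. Summing over $b,c$ proves the lemma.
\end{proof}

\begin{proposition}\label{prospacing}
We have
\[
\mathcal N:=\sum_{(x,x',\phi_1,\phi_2)}\frac1{\mm(x)\mm(x')}\preceq r,
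\]
where the sum runs over all coincidences.
\end{proposition}

The proof depends on the size of $T$. In both cases we attach to a coincidence the matrix
\begin{equation}\label{eqdelta}
\delta=\phi_2^{-1}\phi_1=I+Q\xi,\qquad\text{where }\xi\Lambda_x\subset\Lambda_x,
\end{equation}
and we use that $(r/Q)^2\preceq r$ by \eqref{eqQr}.

\subsection{The case $T^2\le q$}
Suppose that $(x,x',\phi_1,\phi_2)$ and $(x,x'',\phi_1',\phi_2')$ give the same $\delta$. Then $\psi=\phi_1'\phi_1^{-1}=\phi_2'\phi_2^{-1}$ is counted by $\mm(x')$, and it determines the second coincidence from the first. So the coincidences with given $(x,\delta)$ contribute at most $1$ to $\mathcal N$, and it suffices to count the pairs $(x,\delta)$.

We have
\[
|\delta_{11}|\le3,\qquad|\delta_{12}|\le T_1,\qquad|\delta_{21}|\le T_2,\qquad\delta_{22}\ll T^2.
\]
The number $t=\det\xi$ is an integer, and $\det\delta=1$ gives $\operatorname{tr}\xi=-Qt$. Thus $\operatorname{tr}\delta=2-Q^2t$, as in the counting argument of Sarnak and Xue \cite{SX91}. With $r\xi=\mat abcd$, it follows that
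\[
a\ll\frac rQ,\qquad t\ll\frac{T^2}{Q^2}\le\frac rQ,\qquad d=-a-qt,\qquad bc=ad-r^2t.
\]

If $abc\ne0$, then $a,t$ determine $\xi$ in $O(q^\ve)$ ways, and by \eqref{eqrank} each $\xi$ allows at most $(a,r)$ values of $x$. This gives $\preceq(r/Q)^2$ pairs.

If $a=0$ and $bc\ne0$, then $\xi$ is integral by \eqref{eqrank}, say $\xi=\mat0{b_0}{c_0}{-Qt}$ with $b_0c_0=-t\ne0$. The condition $\xi(x,1)^\top\in\Lambda_x$ implies $b_0\equiv c_0x^2\pmod Q$, which leaves $\preceq(t,Q)r/Q$ values of $x$. Again there are $\preceq(r/Q)^2$ pairs.

If $bc=0$, then $\delta$ is triangular. Its diagonal entries are rational algebraic integers, with product $1$ and with sum $\equiv2\pmod{Q^2}$, so both equal $1$. Hence $\xi$ is integral and has at most one nonzero entry, which is off the diagonal. This entry has size less than $r$ by \eqref{eqTi}, and it is divisible by $r$ because $\xi(x,1)^\top\in\Lambda_x$. So $\delta=I$, which gives at most $r$ pairs. This proves the proposition for $T^2\le q$.

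\subsection{The case $T^2>q$}
Here we show that the total number of coincidences is $\preceq r$.

We first deal with unipotent matrices. Call $(j,j')\in\Z^2$ a \emph{shear at $x$} if
\begin{equation}\label{eqshear}
j+j'x(x+Qj)\equiv0\pmod r.
\end{equation}
Suppose that $\mat1s01$ and $\mat10{s'}1$ both map $\Lambda_x$ onto $\Lambda_{\tilde x}$, and that their difference maps $\Lambda_x$ into $Q\Lambda_{\tilde x}$. Applying these matrices to $(x,1)^\top$ and $(r,0)^\top$, we find that $\tilde x\equiv x+s\pmod r$, and that $(s,-s'x)^\top$ and $(0,s'r)^\top$ lie in $Q\Lambda_{\tilde x}$. Hence $(s,s')=(Qj,Qj')$ for a shear $(j,j')$ at $x$.

Let $n(x;J,J')$ be the number of shears $(j,j')\ne(0,0)$ at $x$ with $|j|\le J$ and $|j'|\le J'$. We claim that
\begin{equation}\label{eqnshear}
\sum_{x\in\mathcal R}n(x;J,J')\preceq JJ'\qquad(0<J,J'<r).
\end{equation}
Indeed, such a shear has $jj'\ne0$, and \eqref{eqshear} leaves at most $(j',r)$ values of $x(x+Qj)$ modulo $r$. If $x,y\in\mathcal R$ give the same value, then $r\mid(x-y)(x+y+Qj)$. When $p^2\mid Q$, the sum $2x+Qj$ of these two factors is not divisible by $p^2$, so there are at most $2p$ choices of $y$ modulo the $p$-part of $r$. When $p^2\nmid Q$, that part is at most $p^4$. So each value is taken at most $P^4$ times, and \eqref{eqnshear} follows.

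For a coincidence, write
\[
r\phi_1=\begin{pmatrix}a_1&*\\c&d_1\end{pmatrix},\qquad r\phi_2=\begin{pmatrix}a_2&b\\ *&d_2\end{pmatrix}.
\]
Then $a_i,d_i\in[r/2,3r/2]$, $|c|\le r/(2T_1)$, and $|b|\le r/(2T_2)$. Since $T_i\ge q^{3/8}\ge r/Q$, we have $|b|,|c|<Q$. The upper left entry of \eqref{eqdelta} gives
\begin{equation}\label{eqhead}
a_1d_2\equiv r^2+bc\pmod q.
\end{equation}

Suppose first that $c=0$. Then $a_1=d_1=r$ by \eqref{eqrank}. Now \eqref{eqhead} gives $Q\mid d_2$, so $Q\mid b$ by \eqref{eqrank}, and $b=0$. In the same way, $b=0$ implies $a_2=d_2=r$ and $c=0$. The coincidences with $bc=0$ are therefore given by shears with $|j|\le T_1/Q$ and $|j'|\le T_2/Q$. By \eqref{eqnshear} and \eqref{eqrange}, their number is $\preceq r+T^2/Q^2\preceq r$.

Now let $bc\ne0$. Call $(x',b,c,a_1,d_2)$ the \emph{head} of the coincidence and $(x,b,c,d_1,a_2)$ its \emph{tail}. For given $b,c$, the congruence \eqref{eqhead} has $\preceq r^2/q$ solutions $(a_1,d_2)$, and each allows at most $(c,r)$ values of $x'$. So the number of heads is
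\begin{equation}\label{eqheads}
\preceq\frac{r^2}{T^2}\cdot\frac{r^2}q\le\Big(\frac rQ\Big)^2.
\end{equation}
By \eqref{eqrank}, there are at most four tails with given $x,b,c$.

For a coincidence $\mathfrak c=(x,x',\phi_1,\phi_2)$, let $h(\mathfrak c)$ and $t(\mathfrak c)$ be the numbers of coincidences sharing its head and its tail respectively. If $(\tilde x,x',\tilde\phi_1,\tilde\phi_2)$ shares its head, then
\[
\tilde\phi_1^{-1}\phi_1=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad\tilde\phi_2^{-1}\phi_2=\begin{pmatrix}1&0\\s'&1\end{pmatrix},
\]
with $cs=d_1-\tilde d_1$ and $bs'=a_2-\tilde a_2$. By the discussion above, $(s/Q,s'/Q)$ is a shear at $x$, and it determines the second coincidence. Therefore
\[
h(\mathfrak c)\le1+n\Big(x;\frac r{Q|c|},\frac r{Q|b|}\Big).
\]

The involution $(x,x',\phi_1,\phi_2)\mapsto(x',x,\phi_1^{-1},\phi_2^{-1})$ preserves the set of coincidences and interchanges $h$ and $t$. So it suffices to count those $\mathfrak c$ with $t(\mathfrak c)\le h(\mathfrak c)$. The ones with $h(\mathfrak c)=1$ are covered by \eqref{eqheads}. For the others, $t(\mathfrak c)$ is at most twice the number of shears in the last display. Grouping them by their tails and using \eqref{eqnshear}, we bound their number by
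\[
8\sum_{0<|b|,|c|<Q}\ \sum_{x\in\mathcal R}n\Big(x;\frac r{Q|c|},\frac r{Q|b|}\Big)\preceq\sum_{0<|b|,|c|<Q}\frac{r^2}{Q^2|bc|}\preceq r.
\]
This completes the proof of Proposition \ref{prospacing}.

\section{Off-diagonal terms with $M$ and $N$ far apart}\label{secfar}
We now prove \eqref{eqgoal}.

\subsection{Estimate for $T\ge q^{1/3}$}
Let $\mathcal U=(\mathcal B\times\mathcal B)\mathbf K\subset G^2$, so that $1/\operatorname{vol}\mathcal U\preceq Q^3$. For $x\in\mathcal R$ define a probability density on $\X^2$ by
\[
\nu_x(\z)=\frac1{\operatorname{vol}\mathcal U}\sum_{\gamma\in\Gamma^2}\mathbf 1_{\mathcal U}\big(\z(x)^{-1}\gamma\z\big).
\]
By unfolding, \eqref{eqSob}, and invariance under $\mathbf K$, we have
\begin{equation}\label{equnfold}
|\Phi(\z(x))|\ll\sum_D\int_{\X^2}|D\Phi|\,\nu_x,\qquad\int_{\X^2}S^{\frac12}\nu_x\ll S(\z(x))^{\frac12}.
\end{equation}
Unfolding also gives
\begin{equation}\label{eqoverlap}
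\int_{\X^2}\nu_x\nu_{x'}\le\frac{\#\{\gamma\in\Gamma^2:\z(x')^{-1}\gamma\z(x)\in\mathcal U\mathcal U^{-1}\}}{\operatorname{vol}\mathcal U}.
\end{equation}

Let $\gamma=(\gamma_1,\gamma_2)$ be counted in \eqref{eqoverlap}, and put $\phi_i=\mat q001\gamma_i\mat q001^{-1}$. We claim that $(x,x',\phi_1,\phi_2)$ is a coincidence. At the real place, $a(M)\gamma_1a(1/M)$ and $a(N)\gamma_2a(1/N)$ lie in $\mathcal B\mathcal B$, which gives condition (2). At the finite places,
\[
u(-x'/q)\gamma_iu(x/q)=\tilde k_i,\qquad k_i=A_{x'}^{-1}\phi_iA_x.
\]
So $k_i\in\Gamma\cap K=\SL(\Z)$ and $k_1\equiv k_2\pmod Q$, which is condition (1).

Put
\[
\nu=\sum_{x\in\mathcal R}\nu_x,\qquad\nu_-=\sum_{x\in\mathcal R}\mm(x)^{-1}\nu_x,\qquad\nu_+=\sum_{x\in\mathcal R}\mm(x)^{\frac12}\nu_x.
\]
H\"older's inequality gives first $\nu\le\nu_-^{1/3}\nu_+^{2/3}$, and then
\[
\int_{\X^2}|D\Phi|\,\nu\le\Big(\int_{\X^2}\frac{|D\Phi|^6}{S^2}\Big)^{\frac16}\Big(\int_{\X^2}S^{\frac12}\nu_+\Big)^{\frac23}\Big(\int_{\X^2}\nu_-^2\Big)^{\frac16}.
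\]

In the first integral we fix $z_1$ and apply Proposition \ref{prosixth} in the variable $z_2$, with
\[
F=D_2F_2,\qquad c_y=D_1F_1(z_1u(y/Q)),\qquad b_y=w(z_1u(y/Q)).
\]
By \eqref{eqFw}, the hypotheses hold after dividing $F$ and $c_y$ by a factor $\preceq1$. Integrating over $z_1$, we see that the first integral is $\preceq Q$.

For the second integral, \eqref{equnfold}, Cauchy's inequality, \eqref{eqS}, and Lemma \ref{lemtube} give the bound
\[
\ll\Big(\sum_xS(\z(x))\Big)^{\frac12}\Big(\sum_x\mm(x)\Big)^{\frac12}\preceq(qr)^{\frac12},
\]
because $r\preceq T^2$. The third integral is $\preceq Q^3\mathcal N\preceq Q^3r$, by \eqref{eqoverlap} and Proposition \ref{prospacing}. Altogether,
\[
\sum_{x\in\mathcal R}|\Phi(\z(x))|\preceq Q^{\frac16}(qr)^{\frac13}(Q^3r)^{\frac16}=qr^{-\frac16}\le q^{\frac89}.
\]

\subsection{Estimate for $q^{1/4}\le T<q^{1/3}$}
In this range a second moment on a single copy of $\X$ is enough. Put $a_0=a(T^{-2})$, so that $z_2(x)=z_1(x)a_0$. Define
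\[
\Phi^*(z)=\sum_D\int_{\mathcal B\mathcal B}\int_{\mathcal B\mathcal B}|D\Phi(zg_1,za_0g_2)|\,dg_1dg_2
\]
and
\[
\mathcal V=(\mathcal B\cap a_0\mathcal Ba_0^{-1})\times\{\tilde k:k\in K(P^2)\}\subset G.
\]
Then $1/\operatorname{vol}\mathcal V\preceq T^2$. By \eqref{eqSob} and invariance under $\mathbf K$, we have $|\Phi(\z(x))|\ll\Phi^*(z_1(x)g)$ for every $g\in\mathcal V$. Hence
\begin{equation}\label{eqCS}
\sum_{x\in\mathcal R}|\Phi(\z(x))|\ll\int_\X\Phi^*\nu^*\le\|\Phi^*\|_2\|\nu^*\|_2,
\end{equation}
where
\[
\nu^*(z)=\frac1{\operatorname{vol}\mathcal V}\sum_{x\in\mathcal R}\sum_{\gamma\in\Gamma}\mathbf 1_{\mathcal V}\big(z_1(x)^{-1}\gamma z\big).
\]
If $z_1(x')^{-1}\gamma z_1(x)\in\mathcal V\mathcal V^{-1}$, then $(\gamma,\gamma)$ is counted in \eqref{eqoverlap}. It gives a coincidence with $\phi_1=\phi_2$, and this matrix is counted by $\mm(x)$. So Lemma \ref{lemtube} yields
\begin{equation}\label{eqnustar}
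\|\nu^*\|_2^2\preceq T^2\sum_{x\in\mathcal R}\mm(x)\preceq T^2r+r^2\ll r^2.
\end{equation}

To bound $\|\Phi^*\|_2$, fix $D,g_1,g_2$ and write
\[
D\Phi(zg_1,za_0g_2)=\sum_{y(\bmod Q)}\Psi(zu(y/Q)),\qquad\Psi(z)=D_1F_1(zg_1)\,D_2F_2(za_0g_2).
\]
The functions $D_iF_i$ have mean zero, $w$ is invariant under $\mathrm{SO}(2)$, and $\|a_0\|\asymp T$. The second part of Lemma \ref{lemmix} and \eqref{eqFw} therefore give
\[
\int_\X\Psi\preceq T^{-1+2\theta},\qquad\|\Psi\|_2^2\preceq\int_\X w(z)w(za_0)\,dz\preceq1+Y^2T^{-1+2\theta}.
\]
The first part of Lemma \ref{lemmix}, applied to $\Psi$ minus its mean, gives
\begin{align*}
\int_\X\Big|\sum_y\Psi(zu(y/Q))\Big|^2dz&\preceq Q^2\Big|\int_\X\Psi\Big|^2+Q\|\Psi\|_2^2\sum_{L\mid Q}\vp(L)L^{-1+2\theta}\\
&\preceq Q^2T^{-2+4\theta}+Q^{1+2\theta}\big(1+Y^2T^{-1+2\theta}\big).
\end{align*}
By Minkowski's inequality, the same bound holds for $\|\Phi^*\|_2^2$. Inserting it and \eqref{eqnustar} into \eqref{eqCS}, we obtain
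\begin{align*}
\frac1q\sum_{x\in\mathcal R}|\Phi(\z(x))|&\preceq T^{-1+2\theta}+Q^{-\frac12+\theta}+Y(QT)^{-\frac12+\theta}\\
&\preceq q^{-\frac{25}{128}}+q^{-\frac{25}{192}}+q^{-\frac{269}{2304}}.
\end{align*}
Each term is at most $q^{-1/9}$. This proves \eqref{eqgoal} in the remaining range, and with it Theorems \ref{thmC}, \ref{thmshift}, and \ref{thmmain}.

\end{document}
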